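\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand\kA{\mathcal{A}}
\newcommand\kC{\mathcal{C}}
\newcommand\kE{\mathcal{E}}
\newcommand\kF{\mathcal{F}}
\newcommand\kP{\mathcal{P}}
\newcommand\kR{\mathcal{R}}
\newcommand\kn{\mathfrak{n}}
\newcommand\km{\mathfrak{m}}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\End}{End}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]

\title{The growth rate of a matrix semigroup and its free subsemigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the exponential growth rate of a finitely generated semigroup of matrices, over any field and for any generating set, is the supremum of the growth rates of its free subsemigroups, whenever it is positive. As a consequence, the growth rate of a group or semigroup of matrices with algebraic entries can be computed to any precision from its generators. Another consequence is that the inequality between entropy, drift and growth is asymptotically sharp on every linear group of exponential growth.
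\end{abstract}

\maketitle

\noindent \textbf{A.M.S. classification:} 20F69; 20M20; 20G15; 11G50; 37H15; 60B15.

\section{Introduction}
The exponential growth rate is one of the simplest asymptotic invariants of a finitely generated group or semigroup. Counting the elements of larger and larger balls gives upper bounds which converge to it. Lower bounds are harder, because relations of all lengths have to be excluded, and the usual way to obtain one is to exhibit a free subsemigroup. We show that for matrices this method loses nothing: free subsemigroups capture the whole growth rate. Over a number field their freeness can be certified by a finite computation, so the growth rate is computable.

\vspace{0.2cm}
By the theorems of Tits \cite{Tits} and Rosenblatt \cite{Ros}, a finitely generated linear group of exponential growth contains a free subsemigroup of rank two. The uniform versions \cite{EMO,Bre} bound the growth rate from below but do not determine it. For semigroups containing singular matrices, Ced\'o and Okni\'nski \cite{CO} conjectured that exponential growth still forces a free subsemigroup of rank two, and proved this in dimension at most $4$. Our main theorem is the sharp quantitative form of that alternative, in every dimension.

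The closest results on the exact rate rely on negative curvature or on semisimplicity. Yang \cite{Yang} constructs free subsemigroups of almost full growth rate in groups acting properly with a contracting element. Skenderi \cite{Ske} does so for the critical exponent of a Zariski dense discrete subgroup of a real semisimple group. Gou\"ezel, Math\'eus and Maucourant \cite{GMM} show that on a hyperbolic group the ratio of entropy to drift can approach the growth rate. We make no assumption of discreteness, invertibility or semisimplicity; polycyclic groups, for instance, are included. Linearity cannot be dropped, since there are torsion groups of exponential growth. The computability statement should be compared with two negative results: freeness of a semigroup of $3\times 3$ integer matrices is undecidable \cite{KBS}, and the entropy of a subshift cannot be computed from an algorithm recognizing its language \cite{Sim}.

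The scheme of the proof is that of Katok's horseshoe theorem \cite{Kat}: we cut a process of maximal entropy into blocks and glue the blocks together in any order. The gluing uses a finite set of letters in general position, as in Abels, Margulis and Soifer \cite{AMS}, and a form of the avalanche principle of Goldstein and Schlag \cite{GS}. When two products coincide, we bound the height of the quotient of their first blocks, using contraction at finitely many places and a first moment estimate at all the others. This way of bounding heights is due to Brofferio \cite{Bro} for affine maps and to Schapira \cite{Sch} for triangular matrices, in the study of Poisson boundaries. In those papers one then counts the elements of small height. Over a general field there are too many of them, and we construct instead a word, inserted between the blocks, which forces the quotient to be trivial.

\section{Statement of results}
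Let $K$ be a field and $\Sigma$ a finite set of $d\times d$ matrices over $K$. We may assume that $K$ is generated by their entries. A word $w$ in the alphabet $\Sigma$ has a length $|w|$ and a product $\pi(w)$. Let $\beta(n)$ be the number of matrices $\pi(w)$ with $|w|\le n$. The sequence $\beta$ is submultiplicative, and the \emph{growth rate} is
$$h:=\lim_{n\to\infty}\frac{\ln\beta(n)}{n}=\inf_{n\ge1}\frac{\ln\beta(n)}{n}.$$
A set $B$ of words is \emph{free} if distinct non-empty sequences of elements of $B$ have distinct products. If the words of a free set $B$ have length at most $N$, the subsemigroup they generate has at least $(\Card B)^k$ elements of length at most $kN$. Hence
\begin{equation}\label{lower}
h\ge \frac1N\ln\Card B.
\end{equation}
Our main result says that this bound is optimal.

\begin{theo}\label{main}
Assume that $h>0$. For every $\epsilon>0$ there are an integer $N\ge1$ and a free set $B$ of words of length at most $N$ such that
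$$\Card B\ge e^{(h-\epsilon)N}.$$
\end{theo}

\begin{theo}\label{comput}
There is an algorithm which, given a finite set $\Sigma$ of square matrices of the same size with algebraic entries and a rational $\epsilon>0$, returns a rational number within $\epsilon$ of $h$.
\end{theo}

Suppose that $\Sigma=\Sigma^{-1}$ generates a group $\Gamma$. A finitely supported probability measure $\mu$ on $\Gamma$ has an asymptotic entropy $h(\mu)$ and a drift $l(\mu)$ for the word metric, and Guivarc'h's inequality says that $h(\mu)\le l(\mu)h$ (see \cite{GMM}). For the uniform measure on $\pi(B)$ we have $h(\mu)=\ln \Card B$ and $l(\mu)\le N$. This gives:

\begin{cor}
If $\Gamma$ is a linear group with $h>0$, then $h$ is the supremum of $h(\mu)/l(\mu)$ over the finitely supported probability measures of positive drift.
\end{cor}

The measures here are not required to be symmetric or to generate $\Gamma$.

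\vspace{0.2cm}
From now on $h>0$. Given a non-zero subspace $V\subset K^d$, consider the words $w$ such that $\pi(w)V=V$, and let $\theta(w)\in GL(V)$ be the restriction of $\pi(w)$. The Zariski closure of these restrictions is an algebraic group. Let $G$ be its identity component, identified with its points over an algebraic closure $\overline K$, and let $\kA$ be the set of the above words with $\theta(w)\in G$. Then $\theta(\kA)$ is a Zariski dense submonoid of $G$.

The proof of Theorem \ref{main} rests on three propositions and a freeness criterion. The terms in them are defined in the next section.

\begin{prop}\label{prop1}
The subspace $V$ can be chosen so that $\kA$ carries a full process.
\end{prop}

We fix such a $V$, and a chain of subgroups of $G$ as in Lemma \ref{chain}.

\begin{prop}\label{prop2}
Let $\eta>0$. There are a full process, of mean length $\ell$ say, and a finite set $\kA_0\subset\kA$ with the following property. For infinitely many $n$, every subset of $\kA^n$ of probability at least $3/4$ contains an $\kA_0$-coherent set with at least $e^{(h-\eta)\ell n}$ elements.
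\end{prop}

\begin{prop}\label{prop3}
Consider a process of mean length $\ell$, a finite family $\kR$ of basic representations and $\eta\in(0,1)$. There is a finite set $F\subset \kA$ such that for all large $n$ one can find a string $t$ and sets $\kE_{a,a'}\subset\kA^n$, for $a,a'\in F$, with the following properties.
\begin{enumerate}
\item The union of the $\kE_{a,a'}$ has probability at least $3/4$.
\item For $g\in\kE_{a,a'}$, the string $aga't$ has length at most $(1+\eta)\ell n$.
\item The string $t$ separates $a\kE_{a,a'}a'$ for every $\rho\in\kR$.
\end{enumerate}
\end{prop}

\begin{lem}\label{criterion}
To each finite $\kA_0\subset\kA$ one can attach a finite family $\kR$ of basic representations with the following property. Let $\kC$ be $\kA_0$-coherent with at least two elements, and let $a,a'\in\kA$. If a string $t$ separates $a\kC a'$ for every $\rho\in\kR$, then the strings $aga't$, $g\in\kC$, spell distinct words, and these form a free set.
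\end{lem}

Theorem \ref{main} follows from these statements. Take the process and $\kA_0$ from Proposition \ref{prop2}, then $\kR$ from Lemma \ref{criterion}, and apply Proposition \ref{prop3}. For infinitely many $n$, one of the sets $\kE_{a,a'}$ contains a coherent set with at least $(\Card F)^{-2}e^{(h-\eta)\ell n}$ elements. We get a free set of this size, made of words of length at most $(1+\eta)\ell n$, and $\eta$ is arbitrary.

\vspace{0.2cm}
Section \ref{secprel} contains the definitions. The three propositions are proved in Sections \ref{sec1}, \ref{sec2} and \ref{sec3}, and Lemma \ref{criterion} in Section \ref{sec2}. Theorem \ref{comput} is proved in Section \ref{secnf}. The appendix contains the proof of a lemma of linear algebra.

\section{Preliminaries}\label{secprel}

\noindent\textbf{Strings and processes:} The elements of $\kA$ are called \emph{letters}, and finite sequences of letters are called \emph{strings}. The strings form a free monoid $\kA^*$, to which $\theta$ extends. A string spells a word in $\Sigma$ by concatenation, and its \emph{length} is the length of this word.

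A \emph{process} is a stationary ergodic sequence $(w_k)_{k\ge1}$ of letters with $|w_1|\ge1$ and finite mean length $\ell=\E|w_1|$. The probability of a set $\kE\subset\kA^n$ means $\pp[(w_1,\dots,w_n)\in\kE]$. The process is \emph{full} if for each $c>0$, uniformly over the sets $\kE\subset\kA^n$ of probability at least $c$,
$$\Card\theta(\kE)\ge e^{h\ell n-o(n)}.$$

\vspace{0.2cm}\noindent\textbf{Heights:} We use two kinds of fields $L$. If $L$ is a number field, its places $v$ are the usual ones, $|\cdot|_v$ extends a standard absolute value of $\Q$, and $n_v$ is the local degree. If $L$ is finitely generated and transcendental over its prime field, we fix a normal projective model of $L$ over the prime field. The places are then its prime divisors, with $|a|_v=\exp(-\deg v\cdot\mathrm{ord}_va)$ and $n_v=1$. In both cases the product formula $\sum_vn_v\ln|a|_v=0$ holds for $a\ne0$. A non-zero $a$ with $|a|_v\le1$ for all $v$ is a root of unity in the first case, and is algebraic over the prime field in the second (see \cite[Chapter 1]{BG}).

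On $L_v^D$ we use the Euclidean norm if $v$ is archimedean and the maximum norm otherwise, and on matrices the operator norm. For a matrix $x$ over $L$ put
$$\Ht(x):=\sum_vn_v\ln^+\|x\|_v.$$
For $D\times D$ matrices we have
\begin{equation}\label{ht}
\Ht(xy)\le\Ht(x)+\Ht(y),\qquad \Ht(x^{-1})\le 2D\Ht(x).
\end{equation}
The second inequality follows from $\|x^{-1}\|_v\le\|x\|_v^{D-1}|\det x|_v^{-1}$ and the product formula.

\vspace{0.2cm}\noindent\textbf{Basic representations:} We often use Burnside's theorem: an absolutely irreducible monoid of matrices spans the full matrix algebra.

\begin{lem}\label{model}
Let $\tau$ be a non-trivial irreducible rational representation of $G$. There are a field $L\subset\overline K$ of one of the two kinds above, and a basis in which the matrices $\tau\theta(w)$, $w\in\kA$, have entries in $L$, such that over $L$ and over each of its finite extensions:
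\begin{enumerate}
\item $\Ht(\tau\theta(w))=O(1+|w|)$ for $w\in\kA$;
\item for some letter $s$ and some place $v$, the spectral radius of $\tau\theta(s)$ at $v$ exceeds $1$.
\end{enumerate}
\end{lem}

\begin{proof}
The trace takes infinitely many values on $\tau\theta(\kA)$. Otherwise it would be constant on the connected group $\tau(G)$, and $\tau$ would be trivial by Burnside's theorem.

In any basis, each entry of $\tau\theta(w)$ has the form $P_1(\pi(w))/P_2(\pi(w))$, where $P_1,P_2$ are fixed polynomials over a finite extension $K'$ of $K$ and $P_2(\pi(w))\neq0$. If some trace is transcendental over the prime field, take $L=K'$. Then (1) follows from \eqref{ht}, and (2) holds at a pole of this trace.

Otherwise the traces lie in the algebraic closure $L_0$ of the prime field in $K'$. This is a finite extension of the prime field and it is infinite, so it is a number field. Choose a basis of the matrix algebra inside $\tau\theta(\kA)$. The trace form shows that every $\tau\theta(w)$ has its coordinates in $L_0$. So the $L_0$-span of $\tau\theta(\kA)$ is a central simple algebra which is a form of the matrix algebra. It splits over a number field $L$, and the Skolem--Noether theorem gives the required basis. If (2) failed, all eigenvalues would be roots of unity of bounded degree, and there would be finitely many traces.

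It remains to prove (1) in this case. Let $A$ be the $\overline\Q$-algebra generated by the entries of $\Sigma$ and the coefficients of the polynomials $P_1,P_2$ for our basis. It is integral over a polynomial ring $\overline\Q[X_1,\dots,X_m]$. Consider the $\overline\Q$-algebra homomorphisms $\phi:A\to\overline\Q$ which send the $X_i$ to roots of unity. The images of a fixed element of $A$ have bounded absolute Weil height, since they are roots of monic polynomials of bounded degree and height. Moreover each non-zero element of $A$ has a non-zero image under some $\phi$, because tuples of roots of unity are Zariski dense. Choose $\phi$ which does not kill $P_2(\pi(w))$. The entry under consideration is algebraic, so it equals $\phi(P_1(\pi(w)))/\phi(P_2(\pi(w)))$, which has height $O(1+|w|)$.
\end{proof}

Let $\tau$, $L$ and the basis be as in Lemma \ref{model}. A \emph{basic representation} is a homomorphism $\rho:\kA^*\to GL_D(L)$ of one of the following two types.
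\begin{itemize}
\item \emph{Simple type:} $\rho=\tau\theta$, and $\tau(G)$ is a simple algebraic group with trivial centre.
\item \emph{Affine type:} $\rho(x)=\begin{pmatrix}\tau\theta(x)&c(x)\\0&1\end{pmatrix}$, and the vector $c(w)$ vanishes for all but finitely many letters $w$. We call $\tau\theta(x)$ the linear part.
\end{itemize}
Let $M$ be the space of all $D\times D$ matrices over $L$ in the simple type, and the space of matrices $\left(\begin{smallmatrix}0&*\\0&0\end{smallmatrix}\right)$ in the affine type. Strings act on $M$ by $x\cdot z=\rho(x)z\rho(x)^{-1}$. The module $M$, its composition factors, and the composition factors of the exterior powers $\Lambda^j\rho$ all come from rational representations of $G$. We always take $L$ large enough for these composition factors to be absolutely irreducible.

Let $M_0\subset M$ be the space of scalar matrices in the simple type, and $0$ in the affine type. Then
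\begin{equation}\label{M0}
\text{a submodule of $M$ with only trivial composition factors lies in $M_0$.}
\end{equation}
Indeed, in the affine type $M$ is isomorphic to $\tau$. In the simple type the perfect group $\tau(G)$ acts unipotently on such a submodule, hence trivially, and Schur's lemma applies.

\vspace{0.2cm}\noindent\textbf{A chain of subgroups and coherent sets:}

\begin{lem}\label{chain}
There are closed normal subgroups $G=G_0\supset\dots\supset G_I=\{1\}$ such that each index $1\le i\le I$ is of one of the following types.
\begin{itemize}
\item[(S)] $G_i=G_{i-1}\cap\ker\tau_i$, where $\tau_i$ is an irreducible rational representation of $G$ whose image is simple with trivial centre.
\item[(C)] $G_{i-1}/G_i$ is central in $G/G_i$.
\item[(U)] $G_i$ is the kernel of a polynomial homomorphism $\psi_i$ from $G_{i-1}$ to the space of a non-trivial irreducible rational representation $\tau_i$ of $G$. Moreover $\tau_i$ is trivial on $G_{i-1}$, and $\psi_i(gug^{-1})=\tau_i(g)\psi_i(u)$ for $g\in G$, $u\in G_{i-1}$.
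\end{itemize}
\end{lem}

\begin{proof}
Let $U$ be the unipotent radical of $G$. The quotient of $G/U$ by its centre is a product of adjoint simple groups, which are simple as abstract groups. A non-trivial irreducible representation of each factor gives a step (S), and one step (C) then leads to $U$.

Take a composition series of the $G$-module $V\otimes\overline K$, and let $\kn$ be the nilpotent algebra of endomorphisms which map each term into the next smaller one. As $U$ acts trivially on irreducible $G$-modules, $U\subset1+\kn$. Refine $\kn\supset\kn^2\supset\cdots$ to a composition series $(\km_j)$ for the conjugation action of $G$. Then $\km_j^2\subset\km_{j+1}$. So $u\mapsto u-1$ induces an equivariant homomorphism from $U\cap(1+\km_j)$ to $\km_j/\km_{j+1}$, with kernel $U\cap(1+\km_{j+1})$. This is a step (C) if $\km_j/\km_{j+1}$ is the trivial module, and a step (U) otherwise.
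\end{proof}

For strings $x,x'$ we write $x\equiv_ix'$ if $\theta(x)G_i=\theta(x')G_i$. A set $\kC\subset\kA^n$ is \emph{$\kA_0$-coherent} if:
\begin{enumerate}
\item[(a)] $\theta$ is injective on $\kC$;
\item[(b)] all strings of $\kC$ have the same letters outside $\kA_0$, in the same positions, and the same number of occurrences of each letter of $\kA_0$;
\item[(c)] if $g,g'\in\kC$ and $g\equiv_ig'$, then for every $k$ the $k$th letters satisfy $g_k\equiv_ig'_k$.
\end{enumerate}

\vspace{0.2cm}\noindent\textbf{Separation:} Fix a place $v$. Each $x\in GL_D(L_v)$ is a diagonal matrix multiplied on both sides by isometries. The absolute values $\sigma_1(x)\ge\dots\ge\sigma_D(x)$ of the diagonal entries are its singular values. We put $\|x\|_{(j)}:=\|\Lambda^jx\|=\sigma_1(x)\cdots\sigma_j(x)$. The next lemma is proved in the appendix.

\begin{lem}\label{track}
Let $X\subset GL_D(L_v)$, let $t=t't''$ in $GL_D(L_v)$, let $0<\alpha\le1$, and let $0=j_0<\dots<j_e=D$. Assume that for $j\in\{j_1,\dots,j_{e-1}\}$ and $x\in X$,
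\begin{equation}\label{T1}
\begin{gathered}
\sigma_{j+1}(t)\le\frac{\alpha^2}{16}\sigma_j(t),\qquad \|t\|_{(j)}\ge\alpha\|t'\|_{(j)}\|t''\|_{(j)},\\
\|txt\|_{(j)}\ge\alpha\|t\|_{(j)}^2\|x\|_{(j)}.
\end{gathered}
\end{equation}
If $x_1t\cdots x_kt=x'_1t\cdots x'_kt$ with all $x_m,x'_m$ in $X$, then $x=x_1$ and $x'=x'_1$ satisfy
\begin{equation}\label{T2}
\|(xt')^{-1}x't'\|\le 256D\alpha^{-6}\max_{1\le i\le e}\frac{\sigma_{j_{i-1}+1}(x't')}{\sigma_{j_i}(xt')}.
\end{equation}
\end{lem}

Let $\rho$ be a basic representation and $X$ a finite set of strings. Consider the pairs $x,x'\in X$ such that $\rho(x)\ne\rho(x')$ and, in the affine type, the two linear parts are equal. A string $t$ \emph{separates $X$ for $\rho$} if for each such pair there are a place $v$, a factorization $t=t't''$, a rational $\alpha\in(0,1]$ and indices $j_i$ for which, after applying $\rho$, \eqref{T1} holds on all of $X$ and \eqref{T2} fails for the pair. By Lemma \ref{track}, such a pair never begins a relation $\rho(xtx_2t\cdots x_kt)=\rho(x'tx'_2t\cdots x'_kt)$ with $x_m,x'_m\in X$.

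Coherence and separation both pass to subsets.

\section{Proof of Proposition \ref{prop1}}\label{sec1}
Order the words in $\Sigma$ by length and then lexicographically. Call a word \emph{normal} if it is the first one with its product. Subwords of normal words are normal, and there are $\beta(n)$ normal words of length at most $n$. Hence the subshift of finite type whose allowed blocks of length $m$ are the normal ones has entropy at least $h$. These subshifts decrease with $m$, so their intersection has entropy at least $h$. Its blocks are normal, so its entropy is exactly $h$. Let $\nu$ be an ergodic measure of entropy $h$ on it. We write $[w]$ for the cylinder of sequences in which the word $w$ starts at position $0$. If $\nu[w]>0$, then $w$ is normal.

Among the non-empty words with $\nu[p]>0$, choose $p$ such that $\pi(p)$ has the least rank, and let $V$ be the image of $\pi(p)$. We have $V\ne0$, since $p$ has proper extensions which are normal. If $\nu[wp]>0$ and $wp$ begins with $p$, then $\pi(w)V$ is the image of $\pi(wp)$. This is contained in $V$, and it equals $V$ by minimality of the rank. So $\theta$ is defined on the word read between two successive visits to $[p]$.

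The first return map to $[p]$ is ergodic for $\nu(\,\cdot\mid[p])$. Let $Q$ be the finite group of components of the Zariski closure used to define $G$. Form the skew product on $[p]\times Q$ whose cocycle is the class of the return word, and choose an ergodic invariant probability measure projecting to $\nu(\,\cdot\mid[p])$. Induce again, on a set $[p]\times\{q\}$ of positive measure. The successive return words $w_1,w_2,\dots$ now lie in $\kA$. They are stationary and ergodic, and their mean length $\ell$ is finite by Kac's formula. So they form a process. The law of the underlying sequence in $\Sigma$ is at most $C\nu$, for some constant $C$.

By the ergodic theorem and the Shannon--McMillan--Breiman theorem, with probability tending to $1$ the word $w=w_1\cdots w_n$ satisfies $\nu[w]\le e^{-h\ell n+o(n)}$. A given word $w$ occurs as $w_1\cdots w_n$ with probability at most $C\nu[w]$. So on any event of probability at least $c$, the word $w_1\cdots w_n$ takes at least $e^{h\ell n-o(n)}$ values with positive probability. Finally $\theta(w)$ determines $\pi(wp)$, and $wp$ is normal, so $\theta$ is injective on these values. The process is full. \hfill$\square$

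\section{The freeness criterion and proof of Proposition \ref{prop2}}\label{sec2}

\noindent\textbf{Proof of Lemma \ref{criterion}:} For each step of type (S) we put $\tau_i\theta$ in $\kR$.

Consider a step of type (U). Choose a representative of each class of $\equiv_{i-1}$ in $\kA_0$. Let $\bar w$ be the representative of $w$ if $w\in\kA_0$, and let $\bar w=w$ for the other letters. Extend the bar to strings letter by letter, and set
$$c(x):=\psi_i\big(\theta(x)\theta(\bar x)^{-1}\big).$$
By equivariance, $c(xy)=c(x)+\tau_i\theta(x)c(y)$, and $c$ vanishes on the letters outside $\kA_0$. Take $L$ and a basis for $\tau_i$ from Lemma \ref{model}. The coordinates of the vectors $c(x)$ lie in a finite dimensional $L$-subspace of $\overline K$. Expanding them in a basis of this subspace gives finitely many cocycles over $L$, which together determine $c$. We put the corresponding representations of affine type in $\kR$.

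Now let $y=x_1t\cdots x_kt$ and $y'=x'_1t\cdots x'_kt$, with $x_m,x'_m\in a\kC a'$, and assume that $\theta(y)=\theta(y')$. We show by induction on $i$ that $x_m\equiv_ix'_m$ for all $m$. This is trivial for $i=0$. Assume it for $i-1$. By (c), the strings $x_m$ and $x'_m$ are then congruent modulo $G_{i-1}$ letter by letter.

If $i$ is of type (S), let $\rho=\tau_i\theta$. Separation gives $\rho(x_1)=\rho(x'_1)$. Cancelling and repeating, we get $\rho(x_m)=\rho(x'_m)$ for all $m$, so $x_m\equiv_ix'_m$.

If $i$ is of type (U), then $\bar x_m=\bar x'_m$ by (b). So $\bar y=\bar y'$ and $c(y)=c(y')$. Thus $\rho(y)=\rho(y')$ for each $\rho$ attached to this step. The linear parts of $x_m$ and $x'_m$ agree, since $\tau_i$ is trivial on $G_{i-1}$. As before, separation gives $\rho(x_m)=\rho(x'_m)$ for all $m$. Hence $c(x_m)=c(x'_m)$, which means that $x_m\equiv_ix'_m$.

If $i$ is of type (C), define the bar in the same way, so that again $\bar x_m=\bar x'_m$. Modulo $G_i$, the element $\theta(x_m)$ is the product of $\theta(\bar x_m)$ and of the central elements $\theta(w)\theta(\bar w)^{-1}$, where $w$ runs over the letters of $x_m$. By (b) the same product is obtained for $x'_m$.

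For $i=I$ we get $\theta(x_m)=\theta(x'_m)$, and so $x_m=x'_m$ by (a). Thus there is no relation between distinct sequences with the same number of terms. Suppose finally that two sequences $y,y'$, with $k<k'$ terms, have the same product. For every $b\in a\kC a't$, the sequences $yby'$ and $y'by$ have the same product and the same number of terms, so they are equal. Then every $b$ equals the $(k+1)$th term of $y'$, which is impossible since $\Card\kC\ge2$. \hfill$\square$

\vspace{0.2cm}\noindent\textbf{Proof of Proposition \ref{prop2}:} Put $\delta=\eta/(5I+5)$ and start from a full process. Since $\Sigma$ is finite and $\E|w_1|<\infty$, the letter $w_1$ has finite Shannon entropy. For $1\le i\le I$, let $H_i(m)$ be the entropy of $\theta(w_1\cdots w_m)G_i$. It is subadditive in $m$, so $H_i(m)/m$ converges to its infimum $h_i$. Fix $m$ such that
$$\sum_{i=1}^I\big(H_i(m)-mh_i\big)\le\delta m.$$
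Group the letters into blocks of $m$, and view each block as one letter. The new sequence is stationary, and its mean length, again denoted by $\ell$, is at least $m$. It is the uniform average of at most $m$ ergodic components. Each of them is a full process of mean length $\ell$.

Let $Y_i$ be the sequence of the classes modulo $G_i$ of the first $n$ new letters, and let $Z_i$ be the class of their product. Then
$$\sum_{i=1}^IH(Y_i\mid Z_i)\le\sum_{i=1}^I\big(nH_i(m)-H_i(nm)\big)\le\delta\ell n.$$
Conditional entropy is a concave function of the joint law. So for one of the ergodic components the left side is at most $\delta\ell n$ for infinitely many $n$. This component is our process.

Choose a finite $\kA_0$ so large that, after all letters of $\kA_0$ are identified, the first letter has entropy at most $\delta/2$. Let $Y_0$ record, among the first $n$ letters, those outside $\kA_0$ with their positions, and the number of occurrences of each letter of $\kA_0$. Let $Z_0$ be constant. For large $n$ we have $H(Y_0)\le\delta n$. By Markov's inequality, for infinitely many $n$ the event
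$$-\sum_{i=0}^I\ln\pp(Y_i\mid Z_i)\le4\delta\ell n$$
has probability at least $1/2$. Its intersection with a set of probability at least $3/4$ has probability at least $1/4$. By fullness, this intersection contains a set of at least $e^{h\ell n-o(n)}$ strings on which $\theta$ is injective.

On this set, each value of $Z_i$ occurs with at most $e^{4\delta\ell n}$ values of $Y_i$. For $i=0,\dots,I$ in turn, keep in each fibre of $Z_i$ only the strings with one most frequent value of $Y_i$. The remaining set is coherent. It has at least $e^{(h-4(I+1)\delta)\ell n-o(n)}$ elements, which exceeds $e^{(h-\eta)\ell n}$ for large $n$. \hfill$\square$

\section{Proof of Proposition \ref{prop3}}\label{sec3}
Consider a process and a basic representation $\rho$. By Lemma \ref{model} and \eqref{ht}, the heights of $\rho(w_1)^{\pm1}$ are integrable. By Kingman's subadditive ergodic theorem, the finite limits
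$$\chi_{v,j}:=\lim_{n\to\infty}\frac1n\ln\|\Lambda^j\rho(w_1\cdots w_n)\|_v$$
exist almost surely and in $L^1$. We call the process \emph{active} for $\rho$ if $\chi_{v,1}>0$ for some $v$. The first part of the next lemma is classical (see \cite{FK} for independent real matrices).

\begin{lem}\label{expo}
For all $v$ and $j$, some composition factor $W_{v,j}$ of $\Lambda^j\rho$ satisfies $\frac1n\ln\|W_{v,j}(w_1\cdots w_n)\|_v\to\chi_{v,j}$. If the process is not active, then $\E\Ht(\rho(w_1\cdots w_n))=o(n)$.
\end{lem}

\begin{proof}
Put $\Lambda^j\rho$ in block triangular form, and let $\chi\le\chi_{v,j}$ be the largest exponent of a diagonal block. Given $\delta>0$, convergence in $L^1$ gives $m$ such that the block diagonal part of $\Lambda^j\rho(w_1\cdots w_m)$ has expected log-norm at most $m(\chi+\delta)$. Conjugation by a fixed diagonal matrix does not change the exponents, and can multiply the other blocks by arbitrarily small scalars. By dominated convergence, after such a conjugation the whole matrix has expected log-norm at most $m(\chi+2\delta)$. By subadditivity $\chi_{v,j}\le\chi+2\delta$.

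For the second assertion, $\frac1n\E\ln^+\|\rho(w_1\cdots w_n)\|_v$ tends to $0$ for each $v$. It is bounded by $\E\ln^+\|\rho(w_1)\|_v$, which is summable over the places.
\end{proof}

We now prove the proposition. We may assume that $\kR=\{\rho_1,\dots,\rho_J\}$ is not empty. Let $R$ be the largest dimension of the corresponding modules $M$, and put $\epsilon=\eta/(2R)$. In what follows, $n$ is large and all estimates are uniform in the strings considered.

\vspace{0.2cm}\noindent\textit{First step: the scales.}
Let $P_0$ be the given process. For $1\le i\le J$, let $s_i$ be the letter given by Lemma \ref{model}(2) for $\rho_i$, and let $P_i$ be the constant process equal to $s_i$. It is active for $\rho_i$. For $\rho\in\kR$, the \emph{leading process} is the first of $P_0,\dots,P_J$ which is active for $\rho$. From now on $\chi_{v,j}$ and $W_{v,j}$ refer to the leading process.

By Lemma \ref{expo} there is a sequence $1\le e(n)=o(n)$ such that, whenever $P_i$ is not active for $\rho$, the image under $\rho$ of its first $k\le n$ letters has expected height at most $e(n)$. Set
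$$N_i:=\left\lfloor n\,(e(n)/n)^{i/(J+1)}\right\rfloor,\qquad 0\le i\le J.$$
Then $N_0=n$, $N_{i+1}=o(N_i)$ and $e(n)=o(N_J)$. If $P_i$ is the leading process for $\rho$, we write $N=N_i$. We put $(\gamma,\gamma')=(1,\epsilon)$ if $i=0$, and $(\gamma,\gamma')=(0,1)$ otherwise.

For each $\rho$ fix a place $v_0$ with $\chi_{v_0,1}>0$. Let $\delta>0$ be a small constant, to be chosen in the second step. Take a finite set $\kP$ of places, containing $v_0$ and the archimedean places, such that the first letter $w$ of the leading process satisfies
$$\E\sum_{v\notin\kP}n_v\big(\ln^+\|\rho(w)\|_v+\ln^+\|\rho(w)^{-1}\|_v\big)\le\delta.$$

Let $g$ and $g_0$ be distributed as the first $n$ and the first $\lfloor\epsilon n\rfloor$ letters of $P_0$, and put
$$q:=g_0\,s_1^{N_1}\cdots s_J^{N_J}.$$
Among the strings $g,g_0,s_1^{N_1},\dots,s_J^{N_J}$, those which do not come from the leading process have height $o(N)$ under $\rho$, with probability tending to $1$. For the earlier processes this follows from $e(n)=o(N)$ and Markov's inequality. For the later ones it holds because they contribute only $o(N)$ letters. To the remaining strings we apply Lemma \ref{expo} and the ergodic theorem. So we can fix a value of $g_0$, and a set $\kE\subset\kA^n$ of probability at least $3/4$, such that the following holds for $g\in\kE$ and $\rho\in\kR$.
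\begin{itemize}
\item[(i)] The lengths of $g$ and $q$ are $\ell n+o(n)$ and $\epsilon\ell n+o(n)$.
\item[(ii)] For $v\in\kP$ and $1\le j\le D$, both for $W=\Lambda^j\rho$ and for $W=W_{v,j}$,
$$\ln\|W(g)\|_v=\gamma\chi_{v,j}N+o(N),\qquad\ln\|W(q)\|_v=\gamma'\chi_{v,j}N+o(N).$$
\item[(iii)] The places outside $\kP$ contribute at most $\delta N+o(N)$ to the height of each of $\rho(g)^{\pm1}$ and $\rho(q)^{\pm1}$.
\end{itemize}

\vspace{0.2cm}\noindent\textit{Second step: the vectors which have small height at both ends of $q$.}
Fix $\rho$ and put $H=3(R+1)\delta N$. Let $Z\subset M$ be the $L$-span of the $z\in M$ such that
$$\Ht(z)\le H\quad\text{and}\quad\Ht(q^{-1}\cdot z)\le H.$$
We claim that if $\delta$ is small enough, then for large $n$
\begin{equation}\label{claim}
\text{every submodule of $M$ contained in $Z$ lies in $M_0$.}
\end{equation}
We may assume $Z\ne0$. Choose a basis $z_1,\dots,z_b$ of $Z$ made of such vectors, and a non-zero $b\times b$ minor $\Delta$ of their coordinates. Let $A_v$ be the norm at $v$ of the map $z\mapsto q^{-1}\cdot z$ restricted to $Z\otimes L_v$. Cramer's rule gives
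$$A_v\le C_v\,|\Delta|_v^{-1}\,\max_l\|q^{-1}\cdot z_l\|_v\,\prod_l\max(1,\|z_l\|_v),$$
where $C_v=1$ at the non-archimedean places and $C_v$ depends only on $R$ at the others. By the product formula, $\Ht(\Delta^{-1})=\Ht(\Delta)\le RH+O(1)$. Therefore
$$\sum_vn_v\ln^+A_v\le3RH+O(1).$$

Suppose that a submodule contained in $Z$ has a non-trivial composition factor $W$. It is one of the finitely many composition factors of $M$, in each of which we fix a basis. By Burnside's theorem there are fixed letters $e_l$ such that the entries of $W(q)^{-1}$ are fixed linear combinations of the traces of the matrices $W(e_l)W(q)^{-1}$. The eigenvalues of these matrices are eigenvalues on the submodule. So at $v$ they are bounded by $A_v$ times the norm of $e_l$ on $M$. It follows that
\begin{equation}\label{small}
\Ht(W(q)^{-1})\le3RH+O(1).
\end{equation}

On the other hand,
\begin{equation}\label{compare}
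\Ht(\tau\theta(q))\le C\Ht(W(q)^{-1})+C,
\end{equation}
with $C$ depending only on $\rho$. In the affine type $W$ is isomorphic to $\tau$, and this is \eqref{ht}. In the simple type, $W$ is an injective rational representation of the simple group $\tau(G)$. It is therefore a finite morphism onto a closed subgroup of a special linear group. So the entries of $\tau$ are integral over the $L$-algebra generated by the entries of $W$, and \eqref{compare} follows with the help of \eqref{ht}.

Finally $W_{v_0,1}$ is $\tau\theta$, because $\chi_{v_0,1}>0$ and this is the only non-trivial composition factor of $\rho$. By (ii), $\Ht(\tau\theta(q))\ge\gamma'\chi_{v_0,1}N-o(N)$. This contradicts \eqref{small} and \eqref{compare} as soon as $9CR(R+1)\delta<\gamma'\chi_{v_0,1}$. We fix such a $\delta$ for all $\rho\in\kR$; note that the condition does not involve $\kP$. Now \eqref{claim} follows from \eqref{M0}.

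\vspace{0.2cm}\noindent\textit{Third step: construction of $F$ and $t$.}
Let $\kF$ be a finite dimensional space of regular functions on $G$ which contains, for every $\rho$, the matrix coefficients of the $W_{v,j}$ with $v\in\kP$, and those of the map sending an element of $G$ to the action of its inverse on $M$. Put $f=\dim\kF$.

There are arbitrarily large finite sets $F\subset\kA$ such that the evaluations at any $f$ letters of $F$ form a basis of the dual of $\kF$. Indeed, choosing the letters one at a time, each must avoid finitely many proper closed subsets of the irreducible variety $G$, in which $\theta(\kA)$ is dense. We fix such an $F$, with more elements than $f$ times the total number of triples $(\rho,v,j)$ with $v\in\kP$ and of representations $\rho$. It does not depend on $n$. It has the following two properties.
\begin{itemize}
\item[(F1)] There is $c>0$ such that, for $W=W_{v,j}$ with $v\in\kP$ and for all strings $y,y'$, the inequality $\|W(yay')\|_v\ge c\|W(y)\|_v\|W(y')\|_v$ fails for fewer than $f$ letters $a\in F$.
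\item[(F2)] If $Y$ is a subspace of $M$ not contained in $M_0$, then $a^{-1}\cdot Y\subset Z$ for fewer than $f$ letters $a\in F$.
\end{itemize}
For (F1), there is a matrix $b$ of norm $1$ with $\|W(y)bW(y')\|_v=\|W(y)\|_v\|W(y')\|_v$. By Burnside's theorem, the images of any $f$ letters of $F$ span $\End(W)$. So $b$ is a combination of them with bounded coefficients, and one of them satisfies the inequality. For (F2), the submodule generated by $Y$ is not contained in $Z$, by \eqref{claim}. So there are $z\in Y$ and a linear form $\phi$ vanishing on $Z$ such that $a\mapsto\phi(a^{-1}\cdot z)$ is a non-zero function in $\kF$. It vanishes at fewer than $f$ letters of $F$.

Let $t_0$ be the empty string, and let $Y_0=M$ for each $\rho$. For $1\le k\le R$ set
$$t_k:=t_{k-1}a_kq,\qquad Y_k:=q^{-1}\cdot\big(Z\cap a_k^{-1}\cdot Y_{k-1}\big).$$
Here $a_k\in F$ is chosen so that all the inequalities (F1) hold for $(y,y')=(t_{k-1},q)$, and so that $a_k^{-1}\cdot Y_{k-1}\not\subset Z$ for each $\rho$ with $Y_{k-1}\not\subset M_0$. This is possible by the size of $F$. The dimension of $Y_k$ drops at each step until $Y_k\subset M_0$, and this inclusion then persists. Hence
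\begin{equation}\label{YR}
Y_R\subset M_0\quad\text{for every }\rho\in\kR.
\end{equation}

Put $t=t_R$. For each $g\in\kE$, choose $a\in F$ satisfying all the inequalities (F1) for $(t,g)$, and then $a'\in F$ satisfying them for $(tag,t)$. This divides $\kE$ into sets $\kE_{a,a'}$. Assertion (1) of the proposition holds. So does (2), by (i), since $R\epsilon=\eta/2$.

\vspace{0.2cm}\noindent\textit{Fourth step: separation.}
Fix $\rho$ and $a,a'$, and let $X=a\kE_{a,a'}a'$. For $x=aga'\in X$, the string $txt$ is made of $g$, of $2R$ copies of $q$, and of boundedly many letters of $F$. Give these pieces the weights $\gamma$, $\gamma'$ and $0$. If $y$ is a product of consecutive pieces, let $m(y)$ be its total weight. For $v\in\kP$ we have
\begin{equation}\label{straight}
\ln\|\Lambda^j\rho(y)\|_v=m(y)\chi_{v,j}N+o(N).
\end{equation}
Indeed, the upper bound follows from (ii) and submultiplicativity. For $y=txt$ the lower bound follows from (ii) and (F1) for the factor $W_{v,j}$. For any other $y$, write $txt=y'yy''$ and use the upper bounds for $y'$ and $y''$.

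Put $\lambda_{v,j}=\chi_{v,j}-\chi_{v,j-1}$, with $\chi_{v,0}=0$. By \eqref{straight}, at the place $v$,
$$\ln\sigma_j(\rho(y))=m(y)\lambda_{v,j}N+o(N).$$
Let $j_1<\dots<j_{e-1}$ be the indices $j$ with $\lambda_{v,j}>\lambda_{v,j+1}$. Since $m(t)=R\gamma'>0$, at these indices the ratio $\sigma_{j+1}/\sigma_j$ of $\rho(t)$ is exponentially small in $N$. Together with \eqref{straight}, this shows that \eqref{T1} holds for $t'=t_k$, $0\le k\le R$, with a rational $\alpha=e^{-o(N)}$. Moreover $\lambda_{v,j}$ is constant for $j_{i-1}<j\le j_i$, so the right side of \eqref{T2} is $e^{o(N)}$.

Let $x,x'\in X$, with equal linear parts in the affine type. Assume that \eqref{T2} holds for all $v\in\kP$ and all $t'=t_k$. We have to show that $u:=\rho(x)^{-1}\rho(x')$ is the identity. Set
$$z_k:=t_k^{-1}\cdot(u-1)=\rho(xt_k)^{-1}\rho(x't_k)-1\in M.$$
By \eqref{T2}, the places of $\kP$ contribute $o(N)$ to the height of $z_k$. By (iii), the other places contribute at most $2(R+1)\delta N+o(N)$. So for large $n$ both $a_k^{-1}\cdot z_{k-1}$ and
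$$z_k=q^{-1}\cdot(a_k^{-1}\cdot z_{k-1})$$
have height at most $H$. Thus $a_k^{-1}\cdot z_{k-1}\in Z$, and by induction $z_k\in Y_k$. By \eqref{YR} we get $z_R\in M_0$, hence $u-1\in M_0$. In the affine type this says that $u=1$. In the simple type it says that $u$ is a scalar in the group $\tau(G)$, whose centre is trivial, so again $u=1$. This proves (3). \hfill$\square$

\section{The case of a number field}\label{secnf}
We prove Theorem \ref{comput}. Here $K$ is a number field, and so are all the fields $L$. We no longer assume that $h>0$.

Call \emph{certificate} a finite list consisting of:
\begin{itemize}
\item a subspace $V$, equations for groups $GL(V)\supset G=G_0\supset\dots\supset G_I=\{1\}$, the type of each step, and formulas for the maps $\tau_i$ and $\psi_i$;
\item finitely many words $w$ with $\pi(w)V=V$ and $\theta(w)\in G$, and, made of these letters, a set $\kA_0$, an $\kA_0$-coherent set $\kC$ with at least two elements, letters $a,a'$ and a string $t$;
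\item the representatives, number fields and bases which define $\kR$ in Section \ref{sec2};
\item the places, factorizations of $t$, numbers $\alpha$ and indices which witness that $t$ separates $a\kC a'$ for each $\rho\in\kR$.
\end{itemize}
Once $\kR$ is given, the proof of Lemma \ref{criterion} does not use connectedness, density, irreducibility or simplicity. It only uses that the $G_i$ are normal subgroups of $G$, that the $\tau_i$ and $\psi_i$ are homomorphisms, the conditions on kernels, centrality and equivariance in (S), (C) and (U), coherence, and separation. We call the certificate \emph{valid} if these conditions hold.

Validity is decidable. The conditions on the groups and maps are first order statements over $\overline\Q$, which are decided by quantifier elimination. Coherence is a finite check. The inequalities \eqref{T1} and \eqref{T2} compare real algebraic numbers which can be computed from the data, at the finite places as well as at the archimedean ones.

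By Lemma \ref{criterion} and \eqref{lower}, a valid certificate proves that $h\ge\frac1N\ln\Card\kC$, where $N$ is the largest length of a string $aga't$ with $g\in\kC$. If $h>0$, the proof of Theorem \ref{main} produces valid certificates whose bounds tend to $h$. So in all cases $h$ is the supremum of $0$ and of these bounds. The algorithm enumerates the valid certificates, and in parallel computes the upper bounds $\frac1n\ln\beta(n)$. It stops when it has found a lower bound and an upper bound which differ by less than $\epsilon$. \hfill$\square$

\section{Appendix}
\noindent\textbf{Proof of Lemma \ref{track}:} Let $z$ be the common value of the two products. Write $z=PQ=P'Q'$ with $P=x_1t'$ and $P'=x'_1t'$, and put $c=\alpha^3/16$. We first show that
\begin{equation}\label{nocancel}
\|z\|_{(j)}\ge c\|P\|_{(j)}\|Q\|_{(j)}\quad\text{for }j\in\{j_0,\dots,j_e\}.
\end{equation}
By symmetry the same will hold for $P',Q'$. The inequality is trivial for $j=0$ and $j=D$. For another $j$, replace all matrices by their $j$th exterior powers, and rescale $t$ and the elements of $X$ to have norm $1$. Put $\kappa=\alpha^2/16$. By \eqref{T1} we can write $t=\xi\phi+r$, where $\xi$ is a unit column, $\phi$ is a unit row and $\|r\|\le\kappa$. Moreover $|\phi x\xi|\ge\alpha-2\kappa$ for $x\in X$.

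Call a matrix $y$ \emph{good} if $y=\xi\psi+r'$ for some row $\psi$, with $\|r'\|\le\frac\alpha4\|y\|$. The matrix $t$ is good. If $y$ is good, then $\|\psi\|\ge\frac34\|y\|$. For $x\in X$ we have $txy=\xi(\phi xy)+rxy$, so
$$\|txy\|\ge\Big(\frac34(\alpha-2\kappa)-\frac\alpha4-\kappa\Big)\|y\|\ge\frac\alpha4\|y\|.$$
Also $\|rxy\|\le\kappa\|y\|\le\frac\alpha4\|txy\|$, so $txy$ is good. By induction $y:=tx_2t\cdots x_kt$ is good. Write $y=ty_1$. Without the rescaling, the displayed inequality gives both $\|x_1y\|\ge\frac\alpha4\|x_1\|\|y\|$ and $\|y\|\ge\frac\alpha4\|t\|\|y_1\|$. Since $\|t\|\ge\alpha\|t'\|\|t''\|$ and $Q=t''y_1$, we obtain \eqref{nocancel}.

Return to the original matrices. Write $z$ as a diagonal matrix, with entries of decreasing absolute value, multiplied by two isometries. Let $u_1,\dots,u_D$ be the columns of the isometry on the left, and let $\omega_j=u_1\wedge\dots\wedge u_j$. Then $\|z^{-1}\omega_j\|=\|z\|_{(j)}^{-1}$. Since $P^{-1}=Qz^{-1}$, for $j\in\{j_0,\dots,j_e\}$ we get from \eqref{nocancel}
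$$\|P^{-1}\omega_j\|\le\frac1{c\|P\|_{(j)}},\qquad\|P'^{-1}\omega_j\|\le\frac1{c\|P'\|_{(j)}}.$$

For $j\ge1$, the first inequality says that on the span of $P^{-1}u_1,\dots,P^{-1}u_j$, the map $P$ multiplies $j$-dimensional volume by at least $c\|P\|_{(j)}$. It multiplies $(j-1)$-dimensional volumes by at most $\|P\|_{(j-1)}$. So its least singular value on this subspace is at least $c\sigma_j(P)$, and
$$\|P^{-1}u_m\|\le\frac1{c\,\sigma_j(P)}\quad\text{for }m\le j.$$
For $j<D$ and a unit vector $\zeta$, the second inequality gives
$$\|P'\zeta\wedge\omega_j\|\le\|P'\|_{(j+1)}\|P'^{-1}\omega_j\|\le\frac{\sigma_{j+1}(P')}{c}.$$
So for $m>j$ the coordinate of $P'\zeta$ on $u_m$ has absolute value at most $\sigma_{j+1}(P')/c$. For $j_{i-1}<m\le j_i$, use the last bound with $j=j_{i-1}$ and the bound on $\|P^{-1}u_m\|$ with $j=j_i$. Summing over $m$ gives
$$\|P^{-1}P'\zeta\|\le Dc^{-2}\max_i\frac{\sigma_{j_{i-1}+1}(P')}{\sigma_{j_i}(P)},$$
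which is \eqref{T2}. \hfill$\square$

\end{document}
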